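\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem*{theorem*}{Theorem}
\newtheorem*{corollary*}{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand\Diff{\operatorname{Diff}}
\newcommand\im{\operatorname{im}}
\newcommand\diam{\operatorname{diam}}
\newcommand\Id{\operatorname{Id}}
\newcommand\eps{\varepsilon}
\newcommand\R{\mathbb R}
\newcommand\Z{\mathbb Z}
\newcommand\PP{\mathbb P}
\newcommand\cC{\mathcal C}
\newcommand\cG{\mathcal G}
\newcommand\cP{\mathcal P}
\newcommand\cQ{\mathcal Q}
\newcommand\hM{\widehat M}
\newcommand\hf{\widehat f}
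\newcommand\hmu{\widehat\mu}
\newcommand\hnu{\widehat\nu}

\begin{document}

\title[Partial dimensions and continuity of Lyapunov exponents]{Entropy, partial dimensions\\ and the continuity of Lyapunov exponents}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a sharp inequality between the discontinuities of the entropy and of the sum of the positive Lyapunov exponents. It holds for every convergent sequence of invariant measures of $C^\infty$ diffeomorphisms, in every dimension, and its coefficients are the Ledrappier--Young partial dimensions of the limit. It contains the $C^\infty$ surface theorem of Buzzi, Crovisier and Sarig, and needs no entropy gap as in the work of Burguet, Liao and Tong. In dimension three, at every ergodic measure with positive entropy, convergence of the entropy forces convergence of the sum of the positive exponents. For $C^r$ diffeomorphisms we find the optimal error term on surfaces, and show that it does not suffice in higher dimension.
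\end{abstract}

\maketitle

\section*{Introduction}

For a $C^\infty$ diffeomorphism, the entropy and the sum of the positive Lyapunov exponents are upper semi-continuous functions of the invariant measure, and both can jump. Buzzi, Crovisier and Sarig \cite{BCS} discovered that on a surface, at an ergodic measure with positive entropy, the second cannot jump unless the first does. Burguet, Liao and Tong \cite{BLT} recently extended this implication to any dimension, for measures whose entropy exceeds a threshold given by the volume growth rates of the diffeomorphism.

We show that the relevant datum is the way the entropy of the limit is shared among its exponents, however small that entropy is. The outcome is simplest in dimension three.

\begin{theorem*}
Let $f$ be a $C^\infty$ diffeomorphism of a closed three-manifold. Suppose that invariant measures $\nu_k$ converge weak-$*$ to an ergodic measure $\mu$, and that $h(f,\nu_k)\to h(f,\mu)>0$. Then the sum of the positive Lyapunov exponents of $\nu_k$ converges to that of $\mu$.
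\end{theorem*}

This is false in dimension four \cite{BLT}. Combined with the theory of strong positive recurrence \cite{SPR}, our results also give the following.

\begin{corollary*}
Let $f$ be a $C^\infty$ diffeomorphism of a closed three-manifold with positive topological entropy. If its ergodic measures of maximal entropy are all hyperbolic with the same index, then $f$ is strongly positively recurrent. In particular these measures are finite in number and, up to a period, exponentially mixing.
\end{corollary*}

Both statements come from one inequality, valid in all dimensions with no assumption on the measures. We state it next.

\section{Main results}

Let $M$ be a closed $C^\infty$ manifold of dimension $d\ge2$. Measures are Borel probability measures. If $\mu$ is invariant under a diffeomorphism $f$, we denote by $\chi_1(x)\ge\dots\ge\chi_d(x)$ its Lyapunov exponents, by $p(x)$ the number of positive ones, and we set
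$$\Lambda^+(f,\mu):=\int\sum_{j\le p(x)}\chi_j(x)\,d\mu(x).$$
In Theorems \ref{tA}--\ref{tE}, $f_k$ are diffeomorphisms converging to $f$, and $\nu_k$ are $f_k$-invariant measures converging weak-$*$ to $\mu$. The $\nu_k$ need not be ergodic unless we say so. We assume, as we may after extraction, that the limits below exist:
$$h_\infty:=\lim_k h(f_k,\nu_k),\qquad \Lambda_\infty:=\lim_k\Lambda^+(f_k,\nu_k),\qquad \Delta:=\Lambda^+(f,\mu)-\Lambda_\infty .$$

\subsection{The ergodic $C^\infty$ case}
Let $\mu$ be ergodic. Let $\lambda_1>\dots>\lambda_u$ be its distinct positive exponents, with multiplicities $m_i$. Ledrappier and Young \cite{LY} attach to $\lambda_i$ a \emph{partial dimension} $\gamma_i\in[0,m_i]$, and prove that $h(f,\mu)=\sum_i\gamma_i\lambda_i$ (see \S\ref{ss.review}). We share $\gamma_i$ among the $m_i$ copies of $\lambda_i$: if $\chi_j$ is the $l$-th copy, its \emph{weight} is
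\begin{equation}\label{e.weight}
\delta_j:=\min(\gamma_i,l)-\min(\gamma_i,l-1)\in[0,1].
\end{equation}
The weight of a simple exponent is its partial dimension. We have
$$\Lambda^+(f,\mu)=\sum_{j\le p}\chi_j,\qquad h(f,\mu)=\sum_{j\le p}\delta_j\chi_j .$$

\begin{maintheorem}\label{tA}
Suppose that $f_k\to f$ in $\Diff^\infty(M)$ and that $\mu$ is ergodic. Then there are $\beta_1,\dots,\beta_p\in[0,1]$ such that
$$\Lambda_\infty=\sum_{j\le p}\beta_j\chi_j\qquad\text{and}\qquad h_\infty\le\sum_{j\le p}\beta_j\delta_j\chi_j .$$
\end{maintheorem}

When $p=1$ and $h(f,\mu)>0$, this says $h_\infty/h(f,\mu)\le\Lambda_\infty/\Lambda^+(f,\mu)$. For $d=2$ that is Theorem A of \cite{BCS}. In general, put $\delta_*:=\min_{j\le p}\delta_j$, with $\delta_*:=1$ if $p=0$.

\begin{corollary}\label{c.main}
In the setting of Theorem \ref{tA}, $\delta_*\Delta\le h(f,\mu)-h_\infty$. If $d=3$ and $h(f,\mu)>0$, then
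$$0\le\Delta\le\max(\chi_1,|\chi_3|)\Big(1-\frac{h_\infty}{h(f,\mu)}\Big).$$
\end{corollary}

\begin{proof}
We have $h(f,\mu)-h_\infty\ge\sum_j(1-\beta_j)\delta_j\chi_j\ge\delta_*\Delta$. The difference $\Lambda^+(f,\mu)-\Lambda^+(f^{-1},\mu)=\int\log|\det Df|\,d\mu$ is continuous in $(f,\mu)$, so $\Delta$ does not change when all maps are inverted. If $d=3$ and $h(f,\mu)>0$, Ruelle's inequality gives $\chi_1>0>\chi_3$. Hence $f$ or $f^{-1}$ has exactly one positive exponent, and its weight is $h(f,\mu)/\chi_1$ or $h(f,\mu)/|\chi_3|$.
\end{proof}

The theorem of the introduction follows.

\subsection{The non-ergodic case}
For a general $\mu$, let $\lambda_i(x)$, $\gamma_i(x)$, $\delta_j(x)$, $\delta_*(x)$ be the data of the ergodic component $\mu_x$.

\begin{maintheorem}\label{tB}
Suppose that $f_k\to f$ in $\Diff^\infty(M)$. Then there are $f$-invariant measurable functions $\beta_j:M\to[0,1]$ such that
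$$\Lambda_\infty=\int\sum_{j\le p}\beta_j\chi_j\,d\mu\qquad\text{and}\qquad h_\infty\le\int\sum_{j\le p}\beta_j\delta_j\chi_j\,d\mu .$$
In particular, if $\delta_*>0$ almost everywhere and $h_\infty=h(f,\mu)$, then $\Lambda_\infty=\Lambda^+(f,\mu)$.
\end{maintheorem}

\subsection{The $C^r$ case}
Let $\lambda(f):=\lim_n\frac1n\log\|Df^n\|_{\sup}$.

\begin{maintheorem}\label{tC}
Suppose that $f_k\to f$ in $\Diff^r(M)$, where $r\ge2$ is an integer. Then there are $f$-invariant measurable functions $\beta_j:M\to[0,1]$ such that
$$\Lambda_\infty=\int\sum_{j\le p}\beta_j\chi_j\,d\mu\quad\text{and}\quad h_\infty\le\int\sum_{j\le p}\beta_j\delta_j\chi_j\,d\mu+\frac d{r-1}\Delta+\frac dr\lambda(f).$$
\end{maintheorem}

On surfaces we obtain the best possible error term.

\begin{maintheorem}\label{tD}
Let $d=2$ and let $r>1$ be real. Suppose that $f_k\to f$ in $\Diff^r(M)$ and that the $\nu_k$ are ergodic with positive entropy. Then $\chi_2\le0$ $\mu$-almost everywhere. Moreover $\mu=(1-\beta)\mu_0+\beta\mu_1$, with $\beta\in[0,1]$ and $\mu_0,\mu_1$ invariant, where
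$$\Lambda_\infty=\beta\Lambda^+(f,\mu_1)\qquad\text{and}\qquad h_\infty\le\beta h(f,\mu_1)+\frac{\Delta}{r-1}.$$
If $\beta>0$, then $\chi_1>0$ $\mu_1$-almost everywhere.
\end{maintheorem}

Theorem C of \cite{BCS} requires $r>2$ and has $\lambda(f)+\lambda(f^{-1})$ in place of $\Delta$. Note that here $\Delta\le\lambda(f)-\Lambda_\infty$.

\subsection{Additional comments}
The two examples below are built in Section \ref{s.supp}.

\subsubsection{Theorem \ref{tA} is sharp}
The numbers $\beta_j$ can be prescribed independently of each other, and equality can hold.

\begin{example}\label{x.product}
For each $p\ge1$ there are a $C^\infty$ diffeomorphism $f$ in dimension $2p$ and an ergodic measure $\mu$, with $p$ positive exponents and $\delta_*>0$, as follows. For all $0<\alpha_j\le\beta_j\le1$, some sequence of $f$-invariant measures converging to $\mu$ has $\Lambda_\infty=\sum\beta_j\chi_j$ and $h_\infty=\sum\alpha_j\delta_j\chi_j$.
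\end{example}

\subsubsection{Theorem \ref{tD} is sharp}
Buzzi \cite{Buzzi} built surface diffeomorphisms $f_k\to f$ in $\Diff^r(M)$ with $h_{\rm top}(f)=0$ and $h_{\rm top}(f_k)\to\lambda(f)/r>0$. Take ergodic measures $\nu_k$ with $h_\infty=\lambda(f)/r$. Ruelle's inequality gives $\Lambda_\infty\ge\lambda(f)/r$, so $\Delta/(r-1)\le\lambda(f)/r=h_\infty$. Thus equality holds in Theorem \ref{tD}.

\subsubsection{The $C^r$ error depends on the dimension}
Theorems \ref{tB} and \ref{tD} suggest that Theorem \ref{tC} might hold with the error $\Delta/(r-1)$. It does not.

\begin{example}\label{x.Cr}
Let $d\ge4$ and $r>d-3$ be integers, $\theta:=(d-3)/r$, and $\eta>0$. There are $f_k\to f$ in $\Diff^r(S^d)$ and ergodic measures $\nu_k\to\mu$, with $\mu$ ergodic and $\Delta>0$, such that
$$h_\infty\ge\sum_j\beta_j\delta_j\chi_j+(\theta-\theta^2-\eta)\Delta$$
for all $\beta_j\in[0,1]$ satisfying $\Lambda_\infty=\sum_j\beta_j\chi_j$.
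\end{example}

For $d=5$ and $r\ge6$ we have $\theta-\theta^2>1/(r-1)$. For large $r$, an error of order $(d/r)\Delta$ is unavoidable. We do not know the optimal error when $d\ge3$, nor whether the term $\frac dr\lambda(f)$ can be removed.

\subsection{Application to measures of maximal entropy}
Strong positive recurrence (SPR) was introduced in \cite{SPR}. When $h_{\rm top}(f)>0$, it implies that the ergodic measures of maximal entropy (MME) are finite in number and exponentially mixing up to a period. By \cite[Theorem 3.1]{SPR}, $f$ is SPR if there is $\chi>0$ such that, whenever ergodic measures $\nu_k\to\mu$ satisfy $h(f,\nu_k)\to h_{\rm top}(f)$:
\begin{itemize}
\item[(EH)] for some $i$, $\chi_i>\chi$ and $\chi_{i+1}<-\chi$ $\mu$-almost everywhere;
\item[(EC)] $\Lambda^+(f,\nu_k)\to\Lambda^+(f,\mu)$.
\end{itemize}

\begin{corollary}
Let $f\in\Diff^\infty(M)$ with $h_{\rm top}(f)>0$. Suppose that all its ergodic MME are hyperbolic, with the same number $p$ of positive exponents. If $p\in\{1,d-1\}$, or if $\delta_*>0$ for each of them, then $f$ is SPR.
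\end{corollary}

\begin{proof}
If $p=1$ then $\delta_*>0$, and the case $p=d-1$ reduces to this one by inverting $f$. By Theorem \ref{tB}, any limit $\mu$ as above is an MME, hence so are almost all its ergodic components. The same theorem then gives (EC).

For (EH), it is enough to bound the exponents of the ergodic MME away from zero. Let $\nu_k\to\mu$ be ergodic MME, and put $S_j(\nu):=\int(\chi_1+\dots+\chi_j)\,d\nu$. Each $S_j$ is upper semi-continuous by subadditivity, and $S_p(\nu_k)\to S_p(\mu)$ by (EC). Therefore
$$\liminf_k\,(S_p-S_{p-1})(\nu_k)\ge\int\chi_p\,d\mu>0,\qquad\limsup_k\,(S_{p+1}-S_p)(\nu_k)\le\int\chi_{p+1}\,d\mu<0 .$$
The uniform bound follows by compactness.
\end{proof}

For $d=3$ this is the corollary of the introduction.

\subsection{Related works}

\paragraph{\it One expanding direction.}
The upper semi-continuity of the entropy of $C^\infty$ maps is due to Newhouse \cite{Newhouse}, building on Yomdin \cite{Y87}. After \cite{BCS}, Burguet \cite{Bu24} proved for $C^r$ surface diffeomorphisms that $h_\infty\le\beta h(f,\mu_1)+(1-\beta)\alpha$ for each $\alpha>\lambda(f)/r$, with a decomposition of $\mu$ depending on $\alpha$. Theorem \ref{tD} concerns a decomposition which also computes $\Lambda_\infty$. Measures with a single positive exponent in higher dimension are studied in \cite{Zang2,BLY}. Luo and Yang \cite{LuoYang} treat the converse problem of deducing the semi-continuity of the entropy from the continuity of the exponents.

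\medskip
\paragraph{\it Several expanding directions.}
The closest result is Theorem A of \cite{BLT}. Let $\lambda_{\rm sec}(f)$ be the second largest of the growth rates of $\|\wedge^jDf^n\|_{\sup}$, $0\le j<d$. That theorem says that $h_\infty=h(f,\mu)$ implies $\Delta=0$, provided almost every ergodic component of $\mu$ has entropy larger than $\lambda_{\rm sec}(f)$.

This is a special case of Theorem \ref{tB}. Indeed, the entropy of such a component is at most the $p$-th rate, so it exceeds the $(p-1)$-th rate, hence it exceeds $\chi_1+\dots+\chi_{p-1}$. No weight can then vanish. The condition $\delta_*>0$ is much weaker. It depends only on the measure, and it allows zero exponents and arbitrarily small entropy. The paper \cite{BLT} also proves that SPR is stable and that $h_{\rm top}$ is continuous under its gap condition. We do not address these questions.

\medskip
\paragraph{\it Tools.}
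The map $\hf$ of Section \ref{s.tangent} is the covariance recursion of a Kalman filter without model noise. Its relation with the unstable bundle is known in data assimilation \cite{Bocquet}. Limits of measures on spaces of disks are used by Ben Ovadia and Burguet \cite{BOB}. Section \ref{s.LY} adapts the transverse entropy argument of \cite{LY}, in an information-theoretic form in the spirit of \cite{FH}. Its coordinates are the first step in the construction of normal forms \cite{KS}.

\section{A heuristic overview of the proof}

\subsection{The discontinuity of $\Lambda^+$}
Consider the ellipsoid of vectors $v\in T_xM$ with $\sum_{n\ge0}|Df_k^{-n}v|^2\le1$. It spans the unstable space of $\nu_k$. As $k\to\infty$, some of its axes may shrink to zero. The surviving ones span a random invariant subspace $F$ of the unstable space of $\mu$, and $\Lambda_\infty$ is the average of the sum of the exponents in $F$. The number $\beta_j$ is the probability that $\chi_j$ survives. This replaces the neutral blocks of \cite{BCS}.

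\subsection{The bound on the entropy}
Yomdin theory provides, at a small cost in entropy, a chart $\sigma:[0,1]^d\to M$ which contains the current point of the orbit and is contracted in the past. Its derivative therefore takes values in a fixed multiple of the ellipsoid. We make no attempt to control the geometry of these charts. Instead we let $k\to\infty$ and obtain a random degenerate chart, whose derivative at the marked point takes values in $F$.

It remains to bound the entropy of $\mu$ given the chart. This is a sum of exponents multiplied by transverse dimensions. The $i$-th dimension is at most $\gamma_i$, because the marked point is $\mu$-typical. By a quantitative Sard theorem, it is also at most the multiplicity of $\lambda_i$ in $F$, up to $O(1/r)$.

\subsection{Organisation and standing notations}
Sections \ref{s.tangent}, \ref{s.charts} and \ref{s.LY} deal with the ellipsoids, the charts and the transverse dimensions. Section \ref{s.proof} combines them.

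We embed $M$ in some $\R^{d'}$ and use the induced metric. A diffeomorphism is extended to a fixed tubular neighborhood by composing it with the nearest point projection, and its $C^r$ norm is that of the extension. We write $I:=[0,1]^d$. The packing dimension is denoted by $\dim_P$. Thus $\dim_PZ\le t$ if and only if, for each $\eta>0$, $Z$ is covered by countably many sets of upper box dimension less than $t+\eta$.

\section{Tangent dynamics and the sum of the positive exponents}\label{s.tangent}

Let $\hM$ be the compact space of pairs $(x,P)$, where $P$ is a self-adjoint operator on $T_xM$ with $0\le P\le\Id$. For $f\in\Diff^1(M)$, put $S:=Df_x\,P\,Df_x^*$ and
$$\hf(x,P):=\big(f(x),S(\Id+S)^{-1}\big),\qquad\varphi_f(x,P):=\tfrac12\log\det(\Id+S).$$
Both are continuous in $(f,x,P)$, and $\hf$ is injective.

Let $F_P:=\im P$. Define $q_P(v):=\langle P^{-1}v,v\rangle$ on $F_P$, and $q_P:=+\infty$ elsewhere. Every quadratic form $q\ge|\cdot|^2$ on a subspace arises in this way from a unique $P$. For $c>0$,
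\begin{equation}\label{e.closed}
q_P(v)\le c\iff vv^*\le cP .
\end{equation}
If $\hf(x,P)=(f(x),P')$, then $F_{P'}=Df_xF_P$, and $(P')^{-1}=S^{-1}+\Id$ on this space. Hence
\begin{equation}\label{e.ricc}
q_{P'}(Df_xv)=q_P(v)+|Df_xv|^2 .
\end{equation}
Let $E_i(x)$ be the Oseledets space of the positive exponent $\lambda_i(x)$, and set
$$s_i(x,P):=\dim\big(F_P\cap E_i(x)\big).$$
These functions are $\hf$-invariant.

\begin{lemma}\label{l.ricc}
Let $\hmu$ be $\hf$-invariant. Then $F_P=\bigoplus_{i\le u}F_P\cap E_i(x)$ almost everywhere, and $\int\varphi_f\,d\hmu=\int\sum_is_i\lambda_i\,d\hmu$.
\end{lemma}

\begin{proof}
We may assume that $\hmu$ is ergodic. Since $\hf$ is injective, it is invertible modulo null sets. By the Oseledets theorem, the invariant bundle $F=F_P$ is the sum of its intersections with the Oseledets spaces of $f$.

Let $V\subset F$ be a non-zero invariant measurable subbundle. Computing determinants in orthonormal bases, put
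$$\psi_V:=\tfrac12\log\det(q_P|_V),\qquad\varphi_V:=\tfrac12\log\det\big((q_P+|Df\,\cdot|^2)|_V\big)-\psi_V .$$
The function $\varphi_V$ is positive, and it is bounded because $q_P\ge|\cdot|^2$. By \eqref{e.ricc},
$$\varphi_V=\log|\det (Df|_V)|+\psi_V\circ\hf-\psi_V .$$
A bounded measurable coboundary has zero integral. So the sum of the exponents in $V$ is $\int\varphi_V\,d\hmu>0$. Taking for $V$ the intersection of $F$ with one Oseledets space shows that only positive exponents occur in $F$. Taking $V=F$ gives the formula, since $\varphi_F=\frac12\log\det(\Id+P^{1/2}Df^*Df\,P^{1/2})=\varphi_f$.
\end{proof}

Define $P_f(x)$ by
\begin{equation}\label{e.canon}
q_{P_f(x)}(v)=\sum_{n\ge0}|Df_x^{-n}v|^2 .
\end{equation}
It is Borel in $x$, as the decreasing limit of the operators given by the partial sums. By \eqref{e.ricc} its graph is $\hf$-invariant. The \emph{canonical lift} $\hnu$ of an $f$-invariant measure $\nu$ is its image under $x\mapsto(x,P_f(x))$.

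\begin{proposition}\label{p.exponent}
Suppose that $f_k\to f$ in $\Diff^1(M)$ and that the canonical lifts $\hnu_k$ converge to $\hmu$. Then $\hmu$ is $\hf$-invariant, and $\Lambda_\infty=\int\sum_is_i\lambda_i\,d\hmu$.
\end{proposition}

\begin{proof}
The series \eqref{e.canon} converges on the unstable space. So Lemma \ref{l.ricc} gives $\int\varphi_{f_k}\,d\hnu_k=\Lambda^+(f_k,\nu_k)$. Since $\hf_k\to\hf$ and $\varphi_{f_k}\to\varphi_f$ uniformly, $\hmu$ is invariant and $\Lambda_\infty=\int\varphi_f\,d\hmu$. Apply the lemma again.
\end{proof}

\section{Entropy and reparametrizations}\label{s.charts}

\subsection{Review of conditional entropy}

\begin{lemma}\label{l.entropy}
Let $a$ be a random variable taking finitely many values.
\begin{enumerate}[(1)]
\item If $z$ takes values in a compact metric space, then $H(a|z)$ is a concave and upper semi-continuous function of the law of $(a,z)$.
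\item Let $Y$ be a random vector, $\cG$ a $\sigma$-algebra, and $\eta>0$. There is $\rho>0$ such that $H(a|\cG')\le H(a|\cG\vee Y)+\eta$ whenever $\cG'\supset\cG$ and some $\cG'$-measurable $Y'$ satisfies $\PP(|Y-Y'|>\rho)<\rho$.
\item Let $T$ be an automorphism of a Lebesgue space and $\cG\subset T^{-1}\cG$. Suppose $a$ is $\cG$-measurable, and put $a_j:=a\circ T^j$. For any $V$ taking finitely many values,
\begin{equation}\label{e.telescope}
nH(a_1|\cG)\le H(V)+\sum_{j=0}^{n-1}H(a_{j+1}|T^{-j}\cG\vee V).
\end{equation}
Moreover $H(a_1|\cG)$ is the average of its values on the ergodic components.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Concavity holds because conditioning reduces entropy. For a given law, $H(a|z)$ is the infimum of $H(a|\cQ(z))$ over finite partitions $\cQ$ with negligible boundary. Each of these functions is continuous at that law, and dominates $H(a|z)$ at every law.

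(2) Choose a finite partition $\cQ$ with $\PP(Y\in\partial\cQ)=0$ and $H(a|\cG\vee\cQ(Y))\le H(a|\cG\vee Y)+\eta/2$. If $\rho$ is small, then $\cQ(Y)=\cQ(Y')$ with probability close to $1$. Fano's inequality gives $H(\cQ(Y)|\cG')\le\eta/2$.

(3) Put $\cG_j:=T^{-j}\cG$. By the symmetry of mutual information,
\begin{align*}
H(a_1|\cG)-H(a_{j+1}|\cG_j\vee V)&=H(V|\cG_j)-H(V|\cG_j\vee a_{j+1})\\
&\le H(V|\cG_j)-H(V|\cG_{j+1}).
\end{align*}
Summing gives \eqref{e.telescope}. If $V$ is invariant, letting $n\to\infty$ gives $H(a_1|\cG)=H(a_1|\cG\vee V)$. By martingale convergence, $V$ can be replaced by the $\sigma$-algebra of all invariant sets. This is the last assertion.
\end{proof}

\subsection{Yomdin estimates}
Fix an integer $r\ge2$. An \emph{$\eps$-chart} is a $C^r$ map $\sigma:I\to M$ with $\|D^j\sigma\|\le\eps$ for $1\le j\le r$. It need not be injective, nor an immersion.

We use the Yomdin--Gromov algebraic lemma \cite{Gromov,Bu08}: \emph{if $\Pi:\R^d\to\R^{d'}$ is a polynomial of degree at most $r$, then $\{t\in I:|\Pi(t)|\le1\}$ is covered by the images of at most $C(r,d,d')$ $C^r$ maps $\theta:I\to I$, such that the derivatives of $\theta$ and $\Pi\circ\theta$ of orders $1,\dots,r$ are bounded by $1$.} The next lemma is its classical consequence \cite{Y87,Gromov}.

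\begin{lemma}\label{l.yomdin}
There is $\Upsilon=\Upsilon(r,M)$ with the following property. Let $g$ be a diffeomorphism with $\|g\|_{C^r}\le Q$, and let $\eps$ be small enough in terms of $r,Q$. For any $\eps$-chart $\sigma$ and any set $B$ of diameter at most $\eps$, the set $(g\circ\sigma)^{-1}B$ is covered by the images of at most $\Upsilon\|Dg\|_{\sup}^{d/r}$ maps $\theta:I\to I$ such that $\|D\theta\|\le\frac12$ and $g\circ\sigma\circ\theta$ is an $\eps$-chart.
\end{lemma}

\begin{proof}
Let $L:=\|Dg\|_{\sup}\ge1$, $y\in B$ and $\psi:=\eps^{-1}(g\circ\sigma-y)$. The chain rule gives $\|D^r\psi\|\le L+O_{r,Q}(\eps)\le2L$. Cut $I$ into $\lceil(2L)^{1/r}\rceil^d$ equal cubes and rescale each to $I$. On each cube $\|D^r\psi\|\le1$, so $\psi$ differs from a Taylor polynomial $\Pi$ by a map of $C^r$ norm at most $C=C(r,M)$.

The points sent into $B$ satisfy $|\Pi|\le C+1$. Apply the algebraic lemma to $\Pi/(C+1)$. For the resulting maps $\theta$, the derivatives of $\psi\circ\theta$ are bounded in terms of $r,M$. A last subdivision into a bounded number of cubes makes them at most $1$, and makes $\|D\theta\|\le\frac12$.
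\end{proof}

\subsection{Chart processes}
Let $\Sigma$ be the $C^1$ closure of the set of $\eps$-charts. It is compact, and its elements are $C^{r-1}$. Fix a finite Borel partition $(B_a)_{a\in A}$ of $M$ into sets of diameter at most $\eps$. Let $T$ be the shift on the compact space $(M\times\Sigma\times I\times A)^\Z$, whose coordinates are written $(x_n,\sigma_n,t_n,a_n)$. Let $\cC$ be the $\sigma$-algebra generated by $(\sigma_n,a_n)_{n\le0}$. Then $\cC\subset T^{-1}\cC$.

\begin{definition}
A \emph{chart process} over $(g,\nu)$ is a $T$-invariant measure $\PP$ under which $x_0$ has law $\nu$ and, almost surely,
\begin{gather}
x_{n+1}=g(x_n),\qquad\sigma_n(t_n)=x_n,\qquad x_n\in\overline{B_{a_n}},\label{e.C1}\\
\|D(g^{-j}\circ\sigma_n)\|\le2^{-j}\eps\quad\text{for all }j\ge0.\label{e.C2}
\end{gather}
\end{definition}

\begin{proposition}\label{p.process}
Let $g,\eps$ be as in Lemma \ref{l.yomdin}, and let $\nu$ be $g$-invariant. There is a chart process $\PP$ over $(g,\nu)$ such that
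$$h(g,\nu)\le H_\PP(a_1|\cC)+\log\Upsilon+\tfrac dr\log\|Dg\|_{\sup}.$$
\end{proposition}

\begin{proof}
We first define random variables on $(M,\nu)$ for $n\ge0$. Let $x_n:=g^n(x)$, and let $a_n$ be given by $x_n\in B_{a_n}$. Cover $M$ by finitely many $\eps$-charts, and let $\sigma_0$ be the first whose image contains $x$, say $x=\sigma_0(t_0)$.

Given $(\sigma_n,t_n)$, consider the family provided by Lemma \ref{l.yomdin} for $(\sigma_n,B_{a_{n+1}})$. Let $\theta$ be its first member whose image contains $t_n$. Put $\sigma_{n+1}:=g\circ\sigma_n\circ\theta$ and choose $t_{n+1}\in\theta^{-1}(t_n)$. We always take the lexicographically least preimage, so that everything is Borel. Then \eqref{e.C1} holds, and \eqref{e.C2} holds for $j\le n$.

Let $\cP_n$ be the finite partition of $M$ generated by $(\sigma_j,a_j)_{0\le j\le n}$. We claim that
\begin{equation}\label{e.lower}
h(g,\nu)\le\liminf_n\tfrac1nH(\cP_n).
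\end{equation}
Indeed, for $j\le n$, the point $x_j$ is within $2^{j-n}\eps\sqrt d$ of the $\cP_n$-measurable point $g^{j-n}\sigma_n(0)$. Let $\cQ$ be a finite partition. By Lemma \ref{l.entropy}(2) and the invariance of $\nu$, $H(g^{-j}\cQ|\cP_n)\to0$ as $n-j\to\infty$. So $H(\bigvee_{j<n}g^{-j}\cQ)\le H(\cP_n)+o(n)$, which proves the claim.

On the other hand,
\begin{equation}\label{e.chain}
H(\cP_n)=H(\cP_0)+\sum_{j<n}H(a_{j+1}|\cP_j)+\sum_{j<n}H(\sigma_{j+1}|\cP_j\vee a_{j+1}),
\end{equation}
and each term of the last sum is at most $\log(\Upsilon\|Dg\|_{\sup}^{d/r})$.

Extend the sequence to $n<0$ by a constant. Let $\PP^0$ be its law and $\PP^{(n)}:=\frac1n\sum_{j<n}T^j_*\PP^0$. By concavity, $H_{\PP^{(n)}}(a_1|\cC)\ge\frac1n\sum_{j<n}H(a_{j+1}|\cP_j)$. Conditions \eqref{e.C1} and \eqref{e.C2} are closed, so any limit point $\PP$ of $\PP^{(n)}$ is a chart process over $(g,\nu)$. It satisfies the inequality by upper semi-continuity.
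\end{proof}

\subsection{Curves on surfaces}\label{ss.curves}
This subsection is used only for Theorem \ref{tD}. Let $d=2$ and $r=\bar r+\alpha$, with $\bar r\ge1$ an integer and $0<\alpha\le1$. For a map $\psi$ on $[0,1]$, let $[\psi]$ be the largest of the sup norms of $\psi',\dots,\psi^{(\bar r-1)}$ and of the $\alpha$-H\"older constant of $\psi^{(\bar r-1)}$.

An \emph{$\eps$-curve} is a $C^r$ map $\sigma:[0,1]\to M$ with $0<|\sigma'|\le\eps$ and $[\sigma']\le\frac14\min|\sigma'|$. Its affine restrictions are again $\eps$-curves. A $C^1$ limit of $\eps$-curves is either an immersion or a constant. The following lemma is a version of Burguet's reparametrization lemma \cite{Bu12}.

\begin{lemma}\label{l.curves}
There is $\Upsilon=\Upsilon(r,M)$ with the following property. Let $\|g\|_{C^r}\le Q$, let $\eps$ be small enough in terms of $r,Q$, let $\sigma$ be an $\eps$-curve, and let $\diam B\le\eps$. For integers $l\ge l'$, the set of $t$ such that
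$$g(\sigma(t))\in B,\qquad\big\lceil\log^+\|Dg_{\sigma(t)}\|\big\rceil=l,\qquad\Big\lfloor\log\frac{|(g\circ\sigma)'(t)|}{|\sigma'(t)|}\Big\rfloor=l'$$
is covered by the images of at most $\Upsilon e^{(l-l')/(r-1)}$ affine maps $\theta:[0,1]\to[0,1]$ such that $|\theta'|\le\frac12$ and $g\circ\sigma\circ\theta$ is an $\eps$-curve.
\end{lemma}

\begin{proof}
Assume that the set is non-empty, and put $\psi:=(g\circ\sigma)'/(e^{l'}\min|\sigma'|)$. On our set, $1\le|\psi|\le\frac54e$. For small $\eps$ we have $[Dg\circ\sigma]\le1$ and $\|Dg\circ\sigma\|\le2e^l$. Hence $[\psi]\le Ce^{l-l'}$, where $C$ denotes constants depending on $r,M$.

Cut $[0,1]$ into at most $Ce^{(l-l')/(r-1)}$ equal intervals, so that on each of them, after rescaling, $\psi=\Pi+R$ with $\deg\Pi<\bar r$ and $\|R\|_{\sup}+[R]\le\frac1{10}$. Our set lies in $\{\frac12<|\Pi|<4\}$, which is a union of at most $2\bar r$ intervals. On each of these, after rescaling, $[\Pi]\le C$ by the equivalence of norms on polynomials. So $[\psi]\le C$ and $|\psi|\ge\frac25$ there. Cutting each into a bounded number (at least two) of equal parts, we get curves $\zeta=g\circ\sigma\circ\theta$ with $[\zeta']\le\frac14\min|\zeta'|$.

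Such a curve satisfies $|\zeta(t)-\zeta(t')|\ge\frac12\|\zeta'\|_{\sup}|t-t'|$. So $\zeta^{-1}B$ is covered by two intervals of length $\min(1,\eps/\|\zeta'\|_{\sup})$, and these give $\eps$-curves.
\end{proof}

Define \emph{curve processes} as chart processes, with $\eps$-curves in place of $\eps$-charts.

\begin{proposition}\label{p.curves}
Let $f\in\Diff^r(M)$, let $\nu$ be $f$-ergodic with positive entropy, and let $g:=f^N$ with $N\ge2$. For $\eps$ as in Lemma \ref{l.curves}, there is a curve process $\PP$ over $(g,\nu)$ such that
$$h(g,\nu)\le H_\PP(a_1|\cC)+\frac1{r-1}\Big(\int\log^+\|Dg\|\,d\nu-N\Lambda^+(f,\nu)\Big)+O(\log N).$$
The implied constant depends only on $r$, $M$ and a bound for $\|Df^{\pm1}\|_{\sup}$.
\end{proposition}

\begin{proof}
By Ruelle's inequality, $\nu$ is hyperbolic. Let $m_0$ be the normalized restriction of a typical unstable conditional measure to a compact arc of positive measure. We use Zang's form of the Ledrappier--Young theorem (\cite{Zang}, see \cite[\S4.7]{BCS}): \emph{for all $c,\eta>0$ there is $\rho>0$ such that, for large $n$, at least $e^{n(h(f,\nu)-\eta)}$ Bowen $(n,\rho)$-balls are needed to cover a set of $m_0$-measure larger than $c$.}

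The measure $m:=\frac1N\sum_{i<N}f^i_*m_0$ is carried by finitely many $\eps$-curves inside unstable manifolds. Repeat the construction of Proposition \ref{p.process} on $(M,m)$, starting from these curves. At step $j$, use Lemma \ref{l.curves} with the integers $(l_j,l_j')$ determined by $t_j$. By the ergodic theorem, $\frac1n\sum_{j<n}g^j_*m\to\nu$, so the limit is a curve process over $(g,\nu)$.

Inequality \eqref{e.lower} remains true. Indeed, for $i<N$, each atom of $f^{-i}\cP_n$ is covered by a number of Bowen $(nN,\rho)$-balls for $f$ that is bounded independently of $n$. So the atoms of $m_0$-measure at least $e^{-nN(h(f,\nu)-2\eta)}$ have total mass tending to $0$. This gives \eqref{e.lower} for each $f^i_*m_0$, hence for $m$ by concavity.

The pair $(l_j,l'_j)$ takes $O(N^2)$ values. Therefore the $j$-th term of the last sum in \eqref{e.chain} is at most $O(\log N)+\frac1{r-1}\int(l_j-l_j')\,dm$. Since $\sigma_j'(t_j)$ spans the unstable direction at $x_j$, the ergodic theorem gives
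$$\limsup_n\frac1n\sum_{j<n}\int(l_j-l'_j)\,dm\le\int\log^+\|Dg\|\,d\nu-N\Lambda^+(f,\nu)+2 .$$
We conclude as before.
\end{proof}

\section{Transverse dimensions of a chart process}\label{s.LY}

In this section $g\in\Diff^r(M)$, with $r\ge2$ an integer, and $\mu$ is $g$-ergodic. The data $\lambda_i,m_i,E_i,\gamma_i$ refer to $(g,\mu)$.

\subsection{Statement}

\begin{proposition}\label{p.LY}
Let $\PP$ be an ergodic chart process over $(g,\mu)$ in which $a_0$ is a function of $x_0$. Let $s_1,\dots,s_u$ be integers. Suppose that, almost surely, $\im D\sigma_0(t_0)\subset F_1\oplus\dots\oplus F_u$ for some subspaces $F_i\subset E_i(x_0)$ of dimension $s_i$. Then
$$H_\PP(a_1|\cC)\le\sum_{i\le u}\lambda_i\min\Big(\gamma_i,\ s_i+\frac d{r-1}\Big).$$
\end{proposition}

\subsection{Review of strong unstable manifolds}\label{ss.review}
We recall standard facts from \cite{Ruelle,LY,BP}. Put $\lambda_{u+1}:=0$ and $W^0(x):=\{x\}$. For $1\le i\le u$ and almost every $x$, the set
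$$W^i(x):=\big\{y:\limsup_n\tfrac1n\log d(g^{-n}x,g^{-n}y)\le-c\big\}$$
does not depend on $c\in(\lambda_{i+1},\lambda_i)$. It is an injectively immersed $C^r$ manifold, tangent at $x$ to $E_1\oplus\dots\oplus E_i$. Every point whose backward orbit approaches that of $x$ exponentially lies in $W^u(x)$. This also holds when $u=0$.

A measurable partition $\xi$ is \emph{adapted} to $W^i$ if $g^{-1}\xi$ refines $\xi$ and, almost everywhere, $\xi(x)$ is a relatively compact neighborhood of $x$ in $W^i(x)$. Such partitions exist, and $h_i:=H_\mu(g^{-1}\xi|\xi)$ is finite and independent of $\xi$. With $h_0:=0$, the partial dimensions are given by
$$\gamma_i\lambda_i=h_i-h_{i-1}.$$

Fix $i\geq1$, and fix $\kappa>0$ smaller than a tenth of each gap $\lambda_j-\lambda_{j+1}$, $j\le u$. Let $\mathbb B$ be the unit ball of $\R^{m_1}\times\dots\times\R^{m_i}$. For any $\kappa'>0$, rescaled Pesin charts provide an invariant Borel set $X$ of full measure and a measurable family of $C^r$ embeddings $\Psi_x:\mathbb B\to W^i(x)$, $x\in X$. They satisfy $\Psi_x(0)=x$, $D\Psi_x(0)\R^{m_j}=E_j(x)$, and:
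\begin{itemize}
\item[(P1)] $\phi_x:=\Psi_{g^{-1}x}^{-1}\circ g^{-1}\circ\Psi_x$ maps $\mathbb B$ into itself. The $j$-th block of $A_x:=D\phi_x(0)$ has its singular values in $[e^{-\lambda_j-\kappa},e^{-\lambda_j+\kappa}]$, and $\|\phi_x-A_x\|_{C^r}\le\kappa'$.
\item[(P2)] The bi-Lipschitz constants of $\Psi_{g^{-n}x}$ grow subexponentially in $n$.
\item[(P3)] $W^i(x)=\bigcup_{n\ge0}g^n\Psi_{g^{-n}x}(\mathbb B)$.
\end{itemize}

\subsection{Transverse coordinates}

\begin{lemma}\label{l.tau}
If $\kappa'$ is small, there is a measurable family of surjective $C^r$ submersions $\tau_x:W^i(x)\to\R^{m_i}$, $x\in X$, with $\tau_x(x)=0$ and the following properties.
\begin{enumerate}[(1)]
\item $\tau_{gx}\circ g=L_x\circ\tau_x$, where $L_x$ is linear with singular values in $[e^{\lambda_i-\kappa},e^{\lambda_i+\kappa}]$.
\item For $y\in X\cap W^i(x)$, the fiber of $\tau_x$ through $y$ is $W^{i-1}(y)$, and $\ker D\tau_x(y)=E_1(y)\oplus\dots\oplus E_{i-1}(y)$.
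\item For such $y$, $\tau_y=G_{y,x}\circ\tau_x$ for a $C^1$ diffeomorphism $G_{y,x}$ of $\R^{m_i}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\pi$ be the projection onto $\R^{m_i}$. Put $\phi_x^n:=\phi_{g^{-n+1}x}\circ\dots\circ\phi_x$, and let $J_x^n$ be the last block of $D\phi_x^n(0)$. For small $\kappa'$ we have $\|D\phi_x\|\le e^{-\lambda_i+2\kappa}$. By the chain rule and induction on the order of the derivative,
$$\|\phi_x^n\|_{C^r}\le Ce^{-n(\lambda_i-2\kappa)},$$
with $C$ independent of $x$ and $\kappa'$.

Put $\bar\tau_x^n:=(J^n_x)^{-1}\pi\circ\phi_x^n$ and $R_x:=\phi_x-A_x$. Then
$$\bar\tau_x^{n+1}-\bar\tau_x^n=(J_x^{n+1})^{-1}\pi\circ R_{g^{-n}x}\circ\phi_x^n .$$
Since $R_x$ and $DR_x$ vanish at $0$, the $C^r$ norm of this difference is at most $C\kappa'e^{n(\lambda_i+\kappa)}e^{-2n(\lambda_i-2\kappa)}$, which is summable. So $\bar\tau_x^n$ converges to a map $\bar\tau_x$ with
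$$\|\bar\tau_x-\pi\|_{C^r}\le C\kappa',\qquad\bar\tau_{g^{-1}x}\circ\phi_x=J^1_x\,\bar\tau_x .$$
For small $\kappa'$, $\bar\tau_x$ is a submersion whose image contains the ball of radius $\frac12$. Using (P3), define
$$\tau_x:=(J_x^n)^{-1}\circ\bar\tau_{g^{-n}x}\circ\Psi_{g^{-n}x}^{-1}\circ g^{-n}\quad\text{on }g^n\Psi_{g^{-n}x}(\mathbb B).$$
This is a surjective submersion, and it satisfies (1).

Let $y,z\in W^i(x)$, and for large $n$ let $v_n,w_n\in\mathbb B$ be the coordinates of $g^{-n}y,g^{-n}z$. If $\tau_x(y)\ne\tau_x(z)$, then (1) gives $|v_n-w_n|\ge ce^{-n(\lambda_i+\kappa)}$ for some $c>0$. If $\tau_x(y)=\tau_x(z)$, then $|\pi(v_n-w_n)|\le C\kappa'|v_n-w_n|$. For $i=1$ this forces $y=z$. For $i>1$ and small $\kappa'$, it gives $|v_{n+1}-w_{n+1}|\le e^{-\lambda_{i-1}+2\kappa}|v_n-w_n|$. By (P2), for $i>1$,
$$\tau_x(y)=\tau_x(z)\iff\limsup_n\tfrac1n\log d(g^{-n}y,g^{-n}z)\le-\tfrac12(\lambda_{i-1}+\lambda_i).$$
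This identifies the fibers, and shows that they do not depend on the base point in the leaf. Two surjective submersions with the same fibers differ by a diffeomorphism, whence (3). Finally $\ker D\tau_x(y)=\ker D\tau_y(y)$ and $D\bar\tau_y(0)=\pi$, which completes (2).
\end{proof}

\subsection{Two bounds on the transverse dimension}

\begin{lemma}\label{l.gamma}
There is a set $X'\subset X$ of full measure such that, for every $b\in X$,
$$\dim_P\tau_b\big(X'\cap W^i(b)\big)\le\frac{\gamma_i\lambda_i}{\lambda_i-2\kappa}.$$
\end{lemma}

\begin{proof}
Let $\xi$ be adapted to $W^i$. Select measurably a point of $X$ in almost every atom, and let $\tau$ denote the corresponding coordinate on that atom. Let $\xi'$ be the refinement of $\xi$ by the values of $\tau$. It is adapted to $W^{i-1}$, or is the partition into points if $i=1$. Let $\mu^\xi_x,\mu^{\xi'}_x$ be the conditional measures, and put $\xi_n:=g^{-n}\xi$. Note that $\xi_n\vee\xi'=g^{-n}\xi'$.

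Fix $\eta>0$. For almost every $x$ and all large $n$,
\begin{equation}\label{e.three}
\begin{gathered}
\mu_x^\xi(\xi_n(x))\ge e^{-n(h_i+\eta)},\qquad\mu_x^{\xi'}(\xi_n(x))\le e^{-n(h_{i-1}-\eta)},\\
\diam\tau(\xi_n(x))\le e^{-n(\lambda_i-2\kappa)}.
\end{gathered}
\end{equation}
The first two bounds follow from Birkhoff's theorem applied to the conditional information functions. For the third, note that $\sup_{\xi(y)}|\tau_y|$ is finite. It is therefore bounded along points $y=g^{n_l}x$ with $n_{l+1}/n_l\to1$. At these times, $\diam\tau_x(\xi_n(x))=O(e^{-n(\lambda_i-\kappa)})$ by Lemma \ref{l.tau}(1). The bound follows from Lemma \ref{l.tau}(3), since $\xi_n(x)$ decreases with $n$.

Let $Z_m$ be the set where \eqref{e.three} holds for all $n\ge m$. For almost every $x$ there is $m$ with $\mu_x^{\xi'}(Z_m)\ge\frac12$. Then, for $n\ge m$, at least $\frac12e^{n(h_{i-1}-\eta)}$ atoms of $\xi_n$ meet $\xi'(x)\cap Z_m$. Each has $\mu_x^\xi$-measure at least $e^{-n(h_i+\eta)}$, and $\tau$ maps it into the closed ball of center $\tau(x)$ and radius $e^{-n(\lambda_i-2\kappa)}$. So $\tau_*\mu^\xi_x$ gives this ball a mass at least $\frac12e^{-n(\gamma_i\lambda_i+2\eta)}$.

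As $\eta$ is arbitrary, the upper local dimension of $\tau_*\mu_x^\xi$ at $\tau(x)$ is at most $t:=\gamma_i\lambda_i/(\lambda_i-2\kappa)$, for all $x$ in a set $X'$ of full measure. The points where a finite measure has upper local dimension at most $t$ form a set of packing dimension at most $t$ \cite[Chapter 2]{Falconer}. Hence $\dim_P\tau(X'\cap\xi(x))\le t$.

We may assume that each atom meeting $X'$ has interior in its leaf. Then a leaf contains only countably many such atoms, and Lemma \ref{l.tau}(3) finishes the proof.
\end{proof}

The second bound rests on Yomdin's quantitative Sard theorem (\cite{Y83}, \cite[Chapter 9]{YC}): \emph{if $\Phi:[0,1]^n\to\R^m$ is $C^l$, $l\geq 1$, and $s\le n$, then the image of $\{\operatorname{rank}D\Phi\le s\}$ has upper box dimension at most $s+(n-s)/l$.}

\begin{lemma}\label{l.sard}
Let $b\in X$, let $s\geq 0$ be an integer, and let $\sigma:I\to M$ be $C^{r-1}$. Let $Z$ be the set of $t$ such that $\sigma(t)\in W^i(b)$ and
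$$\dim D\tau_b\big(\im D\sigma(t)\cap T_{\sigma(t)}W^i(b)\big)\le s .$$
Then $\dim_P\tau_b(\sigma(Z))\le s+d/(r-1)$.
\end{lemma}

\begin{proof}
Extend $\sigma$ to a neighborhood of $I$. The leaf is a countable union of pieces $\{\psi=0\}$, where $\psi$ is a $C^r$ submersion on an open subset of $M$ to which $\tau_b$ extends from the piece. It suffices to treat one piece.

Let $t\in Z$ be sent to this piece, and let $n$ be the rank of $D(\psi\circ\sigma)(t)$. Choose $n$ components $\psi'$ of $\psi$ such that $D(\psi'\circ\sigma)(t)$ has rank $n$. Then $t$ belongs to the $C^{r-1}$ manifold
$$\mathcal N:=\{\psi'\circ\sigma=0,\ \operatorname{rank}D(\psi'\circ\sigma)=n\},$$
and $T_t\mathcal N=\ker D(\psi\circ\sigma)(t)$. So $D\sigma(t)$ maps $T_t\mathcal N$ into the tangent space of the leaf, and $\tau_b\circ\sigma|_{\mathcal N}$ has rank at most $s$ at $t$. There are finitely many such manifolds $\mathcal N$, and each is a countable union of cubes of dimension at most $d$. Apply Yomdin's theorem to each cube; the bound is trivial for cubes of dimension less than $s$.
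\end{proof}

\subsection{Proof of Proposition \ref{p.LY}}
We identify $\sigma$-algebras with measurable partitions, modulo null sets.

\subsection*{Step 1 (Conditioning on the leaves)}
Let $\cC_i$ be the partition obtained by cutting each atom of $\cC$ according to the leaf $W^i(x_0)$. By \eqref{e.C2}, $\sigma_0(0)\in W^u(x_0)$, so $\cC_u=\cC$.

Suppose that $\cC_i$ is measurable and $i\ge1$. The conditional law of $x_0$ given $\cC_i$ is carried by $X\cap W^i(x_0)$, so we can select a $\cC_i$-measurable point $b$ in this set. Put
$$Y:=\tau_b(x_0).$$
By Lemma \ref{l.tau}(2), $\cC_{i-1}=\cC_i\vee Y$. By induction all the $\cC_i$ are measurable. They satisfy $\cC_i\subset T^{-1}\cC_i$, because $g$ permutes the leaves.

Let $e_i:=H(a_1|\cC_i)$. Then $e_u=H(a_1|\cC)$. Also $e_0=0$, since $\cC_0$ determines $x_0$, hence $a_1$. It is therefore enough to prove, for each $i\geq1$ and each small $\kappa$, that
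\begin{equation}\label{e.step}
e_i-e_{i-1}\le(\lambda_i+2\kappa)\,\vartheta,\qquad\vartheta:=\min\Big(\frac{\gamma_i\lambda_i}{\lambda_i-2\kappa},\ s_i+\frac d{r-1}\Big).
\end{equation}

\subsection*{Step 2 (Locating $Y$ with little information)}
Almost surely $x_0\in X'$. Moreover
$$\im D\sigma_0(t_0)\cap T_{x_0}W^i(b)\subset F_1\oplus\dots\oplus F_i ,$$
and by Lemma \ref{l.tau}(2) the image of this space under $D\tau_b$ has dimension at most $s_i$. So $t_0$ lies in the set $Z$ of Lemma \ref{l.sard} for $(b,s_i,\sigma_0)$. Both $b$ and $\sigma_0$ are $\cC_i$-measurable. By Lemmas \ref{l.gamma} and \ref{l.sard}, the conditional law of $Y$ given $\cC_i$ is almost surely carried by a set of packing dimension at most $\vartheta$.

Fix $\eta>0$. For $n\ge1$, let $\rho_n:=e^{-n(\lambda_i+2\kappa)}$ and $K_n:=\lceil\rho_n^{-\vartheta-\eta}\rceil$. In the grid of mesh $\rho_n$, list the $K_n$ cubes of largest conditional probability, breaking ties by a fixed order. This list is $\cC_i$-measurable. By the bound on the dimension, its conditional probability tends to $1$ almost surely.

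Let $V_n$ be the rank in the list of the cube containing $Y$, and let $c_n$ be the center of that cube. If the cube is not listed, put $V_n:=0$ and $c_n:=0$. Then $c_n$ is $(\cC_i\vee V_n)$-measurable, and
\begin{equation}\label{e.V}
H(V_n)\le\log(K_n+1),\qquad\PP\big(|Y-c_n|\le\sqrt d\,\rho_n\big)\to1 .
\end{equation}

\subsection*{Step 3 (Propagation up to time $n$)}
Let $b_j:=b\circ T^j$ and $Y_j:=Y\circ T^j$. By Lemma \ref{l.tau}, there is a unique map $\Gamma_j$ with $\tau_{b_j}\circ g^j=\Gamma_j\circ\tau_b$. It depends only on $b$ and $b_j$, so $\Gamma_j(c_n)$ is $(T^{-j}\cC_i\vee V_n)$-measurable. We have $Y_j=\Gamma_j(Y)$ and
$$\Gamma_j=G_{b_j,x_j}\circ L_{x_{j-1}}\cdots L_{x_0}\circ G_{x_0,b}.$$

The map $G_{x_0,b}$ is $C^1$ and vanishes at $Y$. By \eqref{e.V}, with probability tending to $1$ we have $|G_{x_0,b}(c_n)|\le e^{n\kappa/2}\rho_n$, and therefore
$$|L_{x_{j-1}}\cdots L_{x_0}G_{x_0,b}(c_n)|\le e^{-n\kappa/2}\qquad(0\le j<n).$$
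The random map $G_{b_j,x_j}$ is continuous, sends $0$ to $Y_j$, and has a law independent of $j$. Hence, for each $\rho>0$,
$$\max_{0\le j<n}\PP\big(|\Gamma_j(c_n)-Y_j|>\rho\big)\xrightarrow[n\to\infty]{}0 .$$

\subsection*{Step 4 (Completion of the proof)}
Apply Lemma \ref{l.entropy}(2) to $(a_1,Y,\cC_i)$, and transport it by $T^j$. For large $n$ and all $0\le j<n$, Step 3 gives
$$H(a_{j+1}|T^{-j}\cC_i\vee V_n)\le H(a_1|\cC_i\vee Y)+\eta=e_{i-1}+\eta .$$
By \eqref{e.telescope} and \eqref{e.V}, $ne_i\le\log(K_n+1)+n(e_{i-1}+\eta)$. Divide by $n$, let $n\to\infty$, and then let $\eta\to0$. This proves \eqref{e.step}. \qed

\section{Proof of the main theorems}\label{s.proof}

After extraction, we may assume that the canonical lifts $\hnu_k$ converge to a measure $\hmu$, which projects to $\mu$. Theorems \ref{tA}, \ref{tB} and \ref{tC} follow from a lifted statement.

\begin{maintheorem}\label{tE}
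Suppose that $f_k\to f$ in $\Diff^r(M)$, where $r\ge2$ is an integer, and that $\hnu_k\to\hmu$. Then
$$\Lambda_\infty=\int\sum_is_i\lambda_i\,d\hmu,\qquad h_\infty\le\int\sum_i\lambda_i\min\Big(\gamma_i,\ s_i+\frac d{r-1}\Big)d\hmu+\frac dr\lambda(f).$$
\end{maintheorem}

\subsection{Proof of Theorem \ref{tE}}
The identity is Proposition \ref{p.exponent}. For the inequality, fix $N\ge1$ and put $g_k:=f_k^N$, $g:=f^N$.

\subsection*{Step 1 (The limit process)}
The $g_k$ are bounded in $C^r$, so one $\eps$ works for all of them in Lemma \ref{l.yomdin}. Choose the partition $(B_a)$ with $\mu(\partial B_a)=0$. Let $\PP_k$ be the chart process over $(g_k,\nu_k)$ given by Proposition \ref{p.process}. Add to it the coordinates $P_n:=P_{f_k}(x_n)$, so that $(x_0,P_0)$ has law $\hnu_k$.

Along a subsequence, $\PP_k$ converges to a shift-invariant measure $\PP$. Since $g_k^{\pm1}\to g^{\pm1}$ in $C^1$, $\PP$ is a chart process over $(g,\mu)$ with extra coordinates. Under $\PP$, the pair $(x_0,P_0)$ has law $\hmu$, and $(x_1,P_1)=\hf^N(x_0,P_0)$. Moreover $a_0$ is a function of $x_0$, because the boundaries are negligible. By Lemma \ref{l.entropy}(1),
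\begin{equation}\label{e.limit}
Nh_\infty\le H_\PP(a_1|\cC)+\log\Upsilon+\tfrac dr\log\|Df^N\|_{\sup}.
\end{equation}

\subsection*{Step 2 (The charts are tangent to $F$)}
Let $v=D\sigma_0(t_0)w$ with $|w|\le1$. By \eqref{e.C2}, $\PP_k$-almost surely, $|Dg_k^{-j}v|\le2^{-j}\eps$ for all $j\ge0$. Hence, by \eqref{e.canon},
$$q_{P_0}(v)\le c:=2N\eps^2\sup_k\|Df_k^{-1}\|_{\sup}^{2N}.$$
By \eqref{e.closed}, this means that $vv^*\le cP_0$ for all such $w$. This condition is closed and does not depend on $k$. Therefore
\begin{equation}\label{e.tangent}
\im D\sigma_0(t_0)\subset F_{P_0}\qquad\PP\text{-almost surely.}
\end{equation}

\subsection*{Step 3 (Ergodic components)}
On almost every ergodic component of $\PP$, the invariant functions $\lambda_i(x_0)$, $\gamma_i(x_0)$ and $s_i(x_0,P_0)$ are constant. The law of $x_0$ is then an $f^N$-ergodic component of $\mu_{x_0}$. For $g$ it has exponents $N\lambda_i$ and the same partial dimensions $\gamma_i$, since the leaves are unchanged and the entropies $h_i$ are multiplied by $N$.

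By \eqref{e.tangent} and Lemma \ref{l.ricc}, Proposition \ref{p.LY} applies with $F_i=F_{P_0}\cap E_i(x_0)$. Integrating with Lemma \ref{l.entropy}(3), we get
$$H_\PP(a_1|\cC)\le N\int\sum_i\lambda_i\min\Big(\gamma_i,\ s_i+\frac d{r-1}\Big)d\hmu .$$
Insert this in \eqref{e.limit}, divide by $N$, and let $N\to\infty$. \qed

\subsection{Proof of Theorems \ref{tA}, \ref{tB} and \ref{tC}}
If $\chi_j(x)$ is the $l$-th copy of $\lambda_i(x)$, let $\beta_j(x)$ be the conditional $\hmu$-probability of $\{s_i\ge l\}$ given $x$. This function is $f$-invariant, because $s_i$ is invariant and $f$ is invertible. By \eqref{e.weight},
$$\int\sum_is_i\lambda_i\,d\hmu=\int\sum_j\beta_j\chi_j\,d\mu,\qquad\int\sum_i\min(\gamma_i,s_i)\lambda_i\,d\hmu=\int\sum_j\beta_j\delta_j\chi_j\,d\mu .$$
Since $\gamma_i\le m_i$ and $m_i-s_i$ is a non-negative integer,
$$\min\big(\gamma_i,s_i+\tfrac d{r-1}\big)\le\min(\gamma_i,s_i)+\tfrac d{r-1}(m_i-s_i).$$
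As $\int\sum_i(m_i-s_i)\lambda_i\,d\hmu=\Delta$, Theorem \ref{tC} follows.

The $\beta_j$ do not depend on $r$, so letting $r\to\infty$ gives the inequality of Theorem \ref{tB}. If $h_\infty=h(f,\mu)$ and all the weights are positive, it forces $\beta_j=1$ almost everywhere. Theorem \ref{tA} is the ergodic case. \qed

\subsection{Proof of Theorem \ref{tD}}
An ergodic measure with only positive exponents is carried by a periodic source, and there are countably many sources. So if $\mu\{\chi_2>0\}>0$, then $\mu$ has an atom at a source. Some $f^{-n}$ contracts a neighborhood $U$ of this point strictly into itself, and so does $f_k^{-n}$ for large $k$. Since $\nu_k(U)>0$ for large $k$, recurrence shows that $\nu_k$ is periodic. This contradicts $h(f_k,\nu_k)>0$. Hence $\chi_2\le0$ almost everywhere.

Let $\beta\mu_1$ and $(1-\beta)\mu_0$ be the projections to $M$ of the restrictions of $\hmu$ to the invariant sets $\{P\ne0\}$ and $\{P=0\}$. By Lemma \ref{l.ricc}, $\chi_1>0$ and $F_P=E_1$ on $\{P\ne0\}$. Proposition \ref{p.exponent} gives $\Lambda_\infty=\beta\Lambda^+(f,\mu_1)$.

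Repeat Steps 1 and 2 above with the curve processes of Proposition \ref{p.curves}. We obtain \eqref{e.tangent} and
$$Nh_\infty\le H_\PP(a_1|\cC)+\frac1{r-1}\Big(\int\log^+\|Df^N\|\,d\mu-N\Lambda_\infty\Big)+O(\log N).$$
On an ergodic component where $P_0=0$, we have $\sigma_0'(t_0)=0$, so $\sigma_0$ is constant. Then $\cC$ determines $x_0$, and $H(a_1|\cC)=0$. On any other component,
$$H(a_1|\cC)\le H(a_1|a_0,a_{-1},\dots)\le Nh(f,\mu_{x_0}).$$
Therefore $H_\PP(a_1|\cC)\le N\beta h(f,\mu_1)$. Finally $\frac1N\int\log^+\|Df^N\|\,d\mu\to\Lambda^+(f,\mu)$, because $\chi_2\le0$. Dividing by $N$ and letting $N\to\infty$ ends the proof. \qed

\section{Supplements}\label{s.supp}

\subsection{Construction of Example \ref{x.product}}
Apply \cite[\S8.1]{BCS} to a Newhouse domain defined by a mixing horseshoe $K$. This gives a $C^\infty$ surface diffeomorphism $g$ with the following property. For each invariant measure $m$ on $K$ with positive entropy and all $0<\alpha\le\beta\le1$, there are ergodic measures converging to $m$, whose entropies converge to $\alpha h(g,m)$ and whose positive exponents converge to $\beta\Lambda^+(g,m)$.

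Choose mixing measures $\mu^1,\dots,\mu^p$ on $K$ with positive entropy, and integers $n_j\geq1$ such that $\chi_j:=n_j\Lambda^+(g,\mu^j)$ is strictly decreasing. Let $f:=g^{n_1}\times\dots\times g^{n_p}$ and $\mu:=\mu^1\times\dots\times\mu^p$. Then $\mu$ is ergodic. Its strong unstable manifolds are products, so $\delta_j\chi_j=n_jh(g,\mu^j)$. The products of the approximating measures have the required limits. \qed

\subsection{Construction of Example \ref{x.Cr}}
We perturb a horseshoe so that its slow coordinates record the itinerary. The fast coordinate then becomes a function of the slow ones with vanishing derivative, and its expansion can be cancelled at no cost in entropy.

\medskip
\paragraph{\it The maps.}
Let $s:=d-3$, $0<b<\frac12$ and $0<a<b^r$. Since $2^sa<1$, there are disjoint intervals $J_e=c_e+[0,a]\subset[0,1]$, indexed by $e\in\{0,1\}^s$, with $c_0=0$. Pick $c_*\in[0,1]$ outside them, and put $J_*:=\{c_*\}$. Choose increasing affine maps $\ell_e,\ell_*$ sending $[-2,2]$ to disjoint subintervals of $(-1,1)$.

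We use coordinates $(y,w,z,v)\in\R\times\R^s\times\R\times\R\subset S^d$. On small disjoint boxes around $J_e\times[-1,1]^{s+2}$ and $J_*\times[-1,1]^{s+2}$, consider respectively
\begin{align*}
(y,w,z,v)&\mapsto\big((y-c_e)/a,\ (w-\eps e)/b,\ az,\ \ell_e(v)\big),\\
(y,w,z,v)&\mapsto\big(z+\phi(w),\ w,\ c_*-y,\ \ell_*(v)\big).
\end{align*}
For $\eps=0$ and $\phi=0$, these are orientation preserving affine embeddings with disjoint images. So they extend to some $f\in\Diff^\infty(S^d)$. If $\eps_k\to0$ and $\phi_k\to0$ in $C^r$, a fixed cut-off gives diffeomorphisms $f_k\to f$ in $C^r$ that obey these formulas on slightly smaller boxes.

Fix $\eps_k\downarrow0$. To a word $e_0\dots e_j$ associate the cube
$$\eps_k\Big(\sum_{i\le j}b^ie_i+b^{j+1}\big[0,\tfrac1{1-b}\big]^s\Big).$$
The cubes of distinct words of this length are at distance at least $\frac{1-2b}{1-b}\eps_kb^j$. So there is a smooth function $\psi_{k,j}$, equal to $c_{e_j}$ near each cube, with $\|\psi_{k,j}\|_{C^r}\le C(\eps_kb^j)^{-r}$. Choose $n_k\to\infty$ with $\eps_k^{-r}(a/b^r)^{n_k}\to0$, and put
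$$L_k:=kn_k,\qquad\phi_k:=a^{L_k}c_*+\sum_{n_k\le j<L_k}a^j\psi_{k,j}.$$
Then $\phi_k\to0$ in $C^r$.

\medskip
\paragraph{\it The measures.}
Consider a bi-infinite concatenation of blocks $e_0\dots e_{L_k-1}*$, with $e_j=0$ for $j<n_k$. It is the itinerary of an orbit of $f_k$, defined as follows. We take $z=0$. The coordinate $v$ is determined by the past, and the bounded coordinate $w$ by the future. At position $i$ of a block,
$$y=\sum_{i\le j<L_k}a^{j-i}c_{e_j}+a^{L_k-i}c_* .$$
Only the step at $*$ needs checking. There $y=c_*$, so $z$ remains zero. The point $w$ lies in the cubes of the prefixes of the next block, so $\phi_k(w)$ is the initial value of $y$ for that block.

Let $\nu_k$ be the ergodic measure for which the free symbols are independent and uniform. Then $h_\infty=s\log2$, and $\nu_k$ converges to the uniform Bernoulli measure $\mu$ on the horseshoe of $f$ with symbols $e$, which lies in $\{w=0,z=0\}$. The positive exponents of $\mu$ are $\lambda_1=\log\frac1a$ and $\lambda_2=\log\frac1b$, the latter with multiplicity $s$. The $y$-lines carry all the entropy, so $\delta_1=s\log2/\lambda_1$ and the other weights vanish.

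On the support of $\nu_k$ we have $D\phi_k=0$ at each step $*$. Over one block, the derivative acts on the $(y,z)$-plane as $\operatorname{diag}(a^{-L_k},a^{L_k})$ followed by a quarter turn. The square of this map is $-\Id$. So only the $w$-directions have positive exponents, and $\Lambda_\infty=s\lambda_2$, $\Delta=\lambda_1$.

If $\sum\beta_j\chi_j=\Lambda_\infty$, then $\sum\beta_j\delta_j\chi_j\le\delta_1s\lambda_2$. Hence
$$h_\infty-\sum_j\beta_j\delta_j\chi_j\ge\frac{s\log2}{\lambda_1}\Big(1-\frac{s\lambda_2}{\lambda_1}\Big)\Delta .$$
The coefficient of $\Delta$ tends to $\theta(1-\theta)$ as $b\to\frac12$ and $a\to2^{-r}$. \qed

\end{document}
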